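\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\Usf}{\mathsf{U}}
\newcommand{\Hsf}{\mathsf{H}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}

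\begin{document}

\title[The sharp H\"older threshold for rigidity]{The sharp H\"older threshold for rigidity of symmetric proper holomorphic maps between balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper holomorphic map between unit balls is equivalent to the linear embedding if its symmetry group is non-compact and its modulus of continuity is $o(\sqrt t)$. If the symmetries are Zariski dense, it suffices that the map be $\alpha$-H\"older for every $\alpha<1/2$. Examples in large codimension show that both statements are sharp. The construction also gives, for every finite $s$, non-rational proper maps between balls which are $\Cc^s$ up to the boundary.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how much H\"older regularity forces a proper holomorphic map between balls with many symmetries to be linear. For a holomorphic map $f:\Bb^m\to\Bb^M$, let
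$$
\Gsf_f:=\{(\phi,\psi)\in\Aut(\Bb^m)\times\Aut(\Bb^M): f\circ\phi=\psi\circ f\},
$$
and let $\Gamma_f$ be the projection of this group to $\Aut(\Bb^m)$. We call $f$ \emph{trivial} if $\phi_1\circ f\circ\phi_2(z)=(z,0)$ for some automorphisms $\phi_1,\phi_2$.

A proper map $f$ with $m\geq2$ was known to be trivial in each of the following cases.
\begin{enumerate}
\item $\Gsf_f$ is non-compact, and either $f$ is rational or $\Gamma_f$ contains the center of $\Usf(m)$ (D'Angelo--Xiao~\cite{DX1,DX2}).
\item $\Gsf_f$ is non-compact and $f$ is $\Cc^2$ on $\overline{\Bb^m}$ (Gevorgyan--Wang--Zimmer~\cite{GWZ}).
\item $\Gamma_f$ is Zariski dense and $f$ is $\alpha$-H\"older for some $\alpha>1/2$ (Huang--Park--Skenderi--Srimurthy--Wen--Zimmer~\cite[Theorem 1.3]{HPSSWZ}).
\end{enumerate}
Our first theorem strengthens both (2) and (3). Write
$$
\omega_f(t):=\sup\{\norm{f(z)-f(z')}: z,z'\in\Bb^m,\ \norm{z-z'}\leq t\},
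$$
and let $\Lambda(\Gamma):=\overline{\Gamma\cdot0}\cap\partial\Bb^m$ denote the limit set of a subgroup $\Gamma<\Aut(\Bb^m)$.

\begin{theorem}\label{thm:main}
Let $2\leq m\leq M$. A proper holomorphic map $f:\Bb^m\to\Bb^M$ is trivial under either of the following hypotheses.
\begin{enumerate}
\item $\Gsf_f$ is non-compact, and $\omega_f(t)=o(\sqrt t)$ as $t\to0$.
\item $\Lambda(\Gamma_f)$ lies in no complex affine hyperplane, and $f$ is $\alpha$-H\"older for every $\alpha<1/2$.
\end{enumerate}
\end{theorem}

Part (1) covers every H\"older exponent above $1/2$. Part (2) covers the exponent $1/2$ itself, and its hypothesis on the limit set holds whenever $\Gamma_f$ is Zariski dense~\cite[Proposition 2.7]{HPSSWZ}. Both parts are sharp.

\begin{theorem}\label{thm:sharp}
For each $m\geq2$ there is $M_0=M_0(m)$ such that the following hold for all $M\geq M_0$.
\begin{enumerate}
\item There is a non-trivial $\frac12$-H\"older proper holomorphic map $f:\Bb^m\to\Bb^M$ for which $\Lambda(\Gamma_f)$ spans a complex affine hyperplane. In particular, $\Gsf_f$ is non-compact.
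\item For every $0<\alpha<1/2$ there is a non-trivial $\alpha$-H\"older proper holomorphic map $f:\Bb^m\to\Bb^M$ for which $\Gamma_f$ is Zariski dense.
\end{enumerate}
\end{theorem}

So for $\alpha$-H\"older maps of unrestricted codimension, non-compactness implies triviality exactly when $\alpha>1/2$, and Zariski density implies triviality exactly when $\alpha\geq1/2$.

The examples come from an existence theorem which involves no symmetry.

\begin{theorem}\label{thm:norm}
For all integers $m\geq2$ and $s\geq1$ there is $N=N(m,s)$ with the following property. Let $X$ be a relatively compact domain with smooth strictly pseudoconvex boundary in an $m$-dimensional Stein manifold, and let $\Psi:\partial X\to(0,\infty)$ be smooth. Then there is a $\Cc^s$ map $g:\overline X\to\Cb^N$, holomorphic in $X$, with $\norm{g}^2=\Psi$ on $\partial X$.
\end{theorem}

Continuous solutions go back to L\o w~\cite{Low}; see also Forstneri\v c~\cite{For86} and Dor~\cite{Dor}. For polynomial $\Psi$ on the sphere, Catlin--D'Angelo~\cite{CD} found polynomial solutions, with $N$ depending on $\Psi$. Taking $X=\Bb^m$, $\Psi=1-\abs{e^{z_1}/3}^2$ and $f=(e^{z_1}/3,g)$ in Theorem~\ref{thm:norm} gives the following; compare \cite[Example 5.1]{DX2} for the continuous case.

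\begin{corollary}
For all $m\geq2$ and $s\geq1$ there is a non-rational proper holomorphic map $\Bb^m\to\Bb^{N(m,s)+1}$ which is $\Cc^s$ on $\overline{\Bb^m}$.
\end{corollary}

Forstneri\v c~\cite{For89} proved that proper maps $\Bb^m\to\Bb^M$ of class $\Cc^{M-m+1}$ up to the boundary are rational. By the corollary, no finite order of smoothness independent of $M$ suffices. In particular, Theorem~\ref{thm:main} cannot be reduced to the rational case by regularity alone.

Part of the motivation in~\cite{HPSSWZ} is the conjecture that a H\"older proper map is trivial when $\Gamma_f$ contains a uniform lattice; see \cite[Conjectures 1.4 and 1.5]{HPSSWZ} and the discussion there of the work of Cao--Mok and Yue for $M\leq2m-1$. Theorem~\ref{thm:main} proves it for maps which are $\alpha$-H\"older for all $\alpha<1/2$. We do not settle it in general, since our examples use Schottky groups. They do show that any proof for a smaller exponent must use more about lattices than Zariski density. We also do not determine the least possible $M_0$.

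\subsection{Outline of the proofs}
Theorem~\ref{thm:main} rests on the observation that a proper map is trivial once it sends the complex lines through a \emph{single} boundary point into complex lines (Section~\ref{sec:lines}). For part (1) we verify this by rescaling with automorphisms, a method used in~\cite{GWZ}. For part (2) we follow~\cite{HPSSWZ} in comparing the contraction rates of loxodromic elements, and treat the borderline case with angular derivatives (Section~\ref{sec:rigidity}).

Theorem~\ref{thm:norm} is proved in Section~\ref{sec:norm}. As in~\cite{Low,For86}, we repeatedly add peak functions in directions orthogonal to the map already built. To keep control of derivatives, we impose orthogonality to a whole jet and correct the error to high order. Then the error shrinks by a large power of the ratio between successive scales. This is in the spirit of the isometric embedding schemes of Nash~\cite{Nash} and K\"all\'en~\cite{Kal}. In Section~\ref{sec:examples} we apply the result to quotients of the ball by Schottky groups.

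\section{Background}

\subsection{The ball}
General references are~\cite{Rudin} and \cite[Section 2]{HPSSWZ}. We give $\Bb^m$ the K\"ahler metric with potential $-\log(1-\norm z^2)$, normalized so that $\dist(0,z)=\tanh^{-1}\norm z$. Holomorphic maps between balls do not increase this metric.

A matrix $\gamma=\left(\begin{smallmatrix}A&b\\c^T&d\end{smallmatrix}\right)\in\Usf(m,1)$ acts by $\gamma z=(Az+b)/J(\gamma,z)$, where $J(\gamma,z):=c^Tz+d$. The function $J$ is a cocycle, $\abs{J(\gamma,0)}=\cosh\dist(0,\gamma0)$, and
\begin{equation}\label{eq:J}
J(\gamma,z)=J(\gamma,0)\left(1-\ip{z,\gamma^{-1}0}\right),\qquad 1-\norm{\gamma z}^2=\frac{1-\norm z^2}{\abs{J(\gamma,z)}^2}.
\end{equation}
Every automorphism has a $\mathsf{KAK}$-decomposition $ka_tl$, where $k,l\in\Usf(m)$, $t\geq0$, and
$$
a_t(z)=\frac{(z_1\cosh t+\sinh t,z_2,\dots,z_m)}{z_1\sinh t+\cosh t}.
$$
Differentiating $a_t$ gives, with constants independent of $\gamma$,
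\begin{equation}\label{eq:deriv}
\begin{aligned}
\norm{d\gamma(z)}&\leq C\abs{J(\gamma,0)}^2&&\text{on }\overline{\Bb^m},\\
\norm{d\gamma(z)}&\leq C\abs{J(\gamma,0)}\abs{J(\gamma,z)}^{-2}&&\text{on bounded subsets of }\Cb^m.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:isom}
Let $f:\Bb^m\to\Bb^M$ be holomorphic and $p\in\Bb^m$. The tangent vectors whose length is preserved by $df_p$ form a complex subspace. If this subspace is $\Cb^m$, then $f$ is trivial.
\end{lemma}

\begin{proof}
These vectors are the null vectors of a positive semidefinite Hermitian form, which gives the first claim. For the second, arrange that $p=0$, $f(0)=0$ and $df_0(z)=(z,0)$. Cartan's uniqueness theorem gives $f(z)=(z,h(z))$. Since $\norm{h(z)}^2<1-\norm z^2$, the maximum principle gives $h=0$.
\end{proof}

\subsection{The Siegel domain}\label{sec:siegel}
The Cayley transform
$$
\zeta\mapsto(w,z)=\frac{(1-\zeta_1,\zeta_2,\dots,\zeta_m)}{1+\zeta_1}
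$$
identifies $\Bb^m$ with $\Pc^m:=\{(w,z)\in\Cb\times\Cb^{m-1}:\re w>\norm z^2\}$. It sends $e_1$ to $0$ and is biholomorphic near $e_1$. We denote the image of $-e_1$ by $\infty$. The complex lines through $\infty$ which meet $\Pc^m$ are the \emph{vertical lines} $\{z=\text{const}\}$. The metric has potential $-\log(\re w-\norm z^2)$, and $a_t(w,z)=(e^{-2t}w,e^{-t}z)$.

A \emph{motion} is a map of the form
$$
(w,z)\mapsto\left(w+2\ip{Vz,b}+\norm b^2+i\tau,\ Vz+b\right)
$$
with $V\in\Usf(m-1)$, $b\in\Cb^{m-1}$ and $\tau\in\Rb$. Motions preserve $\re w-\norm z^2$. Every automorphism fixing $\infty$ is a motion composed with some $a_t$, $t\in\Rb$.

An automorphism $\phi$ is loxodromic when its translation length $\lim\frac1n\dist(0,\phi^n0)$ is positive. It is then conjugate to $(w,z)\mapsto(\lambda^2w,\lambda Uz)$, where $U$ is unitary and $-\log\lambda$ is the translation length. We write $x_\phi^+$ and $x_\phi^-$ for its attracting and repelling fixed points, and $L_\phi$ for the complex line through them.

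\section{Lines through one boundary point}\label{sec:lines}

\begin{proposition}\label{prop:vertical}
Let $m\geq2$ and let $f=(u,v):\Pc^m\to\Pc^M\subset\Cb\times\Cb^{M-1}$ be a proper holomorphic map. If $v(w,z)$ does not depend on $w$, then $f$ is trivial.
\end{proposition}

\begin{proof}
For fixed $z$, the function $u(\cdot,z)$ maps the half-plane $\{\re w>\norm z^2\}$ properly to the half-plane $\{\re u>\norm{v(z)}^2\}$. Proper self-maps of the disc are finite Blaschke products, so
$$
u(w,z)=a(z)w+b(z)+R(w,z),\qquad R(w,z)=\sum_j\frac{c_j(z)}{w-\norm z^2-i\tau_j(z)}.
$$
Here the sum is finite and possibly empty, $a\geq0$, $c_j>0$, $\tau_j\in\Rb$, and
\begin{equation}\label{eq:reb}
\re b(z)=\norm{v(z)}^2-a(z)\norm z^2.
\end{equation}
The functions $u(n,\cdot)/n$ have positive real part and converge pointwise to $a$. By Montel's theorem $a$ is holomorphic, and being real it is constant. The functions $u(n,\cdot)-an$ have real part at least $-a\norm z^2$ and converge pointwise to $b$. So $b$ is holomorphic, and hence so is $R$.

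Suppose $R\not\equiv0$. Since $R\to0$ as $w\to\infty$, it is non-constant, and so $\re R>0$ everywhere. Thus the sum is non-empty for each $z$, and $1/R(\cdot,z)$ is a proper map to the right half-plane with a pole at infinity. Apply the previous paragraph to $1/R$, with $0$ in place of $v$. It yields a constant $a'>0$ and an entire function $b'$ with $\re b'=-a'\norm z^2$. This is impossible because $m\geq2$.

Hence $R=0$, and \eqref{eq:reb} gives $\re u-\norm v^2=a(\re w-\norm z^2)$. So $f$ preserves the metric, and Lemma~\ref{lem:isom} applies.
\end{proof}

\section{Proof of the rigidity theorem}\label{sec:rigidity}

Under either hypothesis of Theorem~\ref{thm:main}, the map $f$ extends continuously to $\overline{\Bb^m}$. Composing $f$ with automorphisms preserves both hypotheses.

\subsection{Non-compact symmetry groups}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Assume $f(0)=0$. Since $\Gsf_f$ is closed and non-compact, and $\psi(0)=f(\phi(0))$ for $(\phi,\psi)\in\Gsf_f$, there are $(\phi_n,\psi_n)\in\Gsf_f$ with $\norm{\phi_n(0)}\to1$. Take $\mathsf{KAK}$-decompositions $\phi_n=k_na_{t_n}l_n$ and $\psi_n=k_n'a_{s_n}l_n'$. The Schwarz lemma gives $s_n\leq t_n$, and properness gives $s_n\to\infty$. Put
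$$
f_n:=(k_n')^{-1}fk_n,\qquad F_n:=l_n'fl_n^{-1}.
$$
Then $\omega_{f_n}=\omega_f$ and $f_na_{t_n}=a_{s_n}F_n$. Along a subsequence, $F_n\to F=l'fl^{-1}$ with $l,l'$ unitary.

In Siegel coordinates write $F_n=(u_n,v_n)$ and $F=(u,v)$. Let $p,p'\in\Pc^m$ lie on one vertical line. The points $a_{t_n}p$ and $a_{t_n}p'$ tend to $0$ and are $O(e^{-2t_n})$ apart. Their images under $f_n$ are $a_{s_n}F_n(p)$ and $a_{s_n}F_n(p')$, which also tend to $0$. The Cayley transforms are bi-Lipschitz near $e_1$, so
$$
e^{-s_n}\norm{v_n(p)-v_n(p')}\leq C\omega_f(Ce^{-2t_n})=o(e^{-t_n}).
$$
As $s_n\leq t_n$, we get $v(p)=v(p')$. By Proposition~\ref{prop:vertical}, $F$ is trivial, and so is $f$.
\end{proof}

\subsection{The critical exponent}
The next lemma extends \cite[Theorem 4.1]{HPSSWZ}.

\begin{lemma}\label{lem:loxo}
Let $f:\Bb^m\to\Bb^M$ be proper, holomorphic, and $\alpha$-H\"older for all $\alpha<1/2$. If $(\phi,\psi)\in\Gsf_f$ and $\phi$ is loxodromic, then so is $\psi$, and we have $f(x_\phi^\pm)=x_\psi^\pm$ and $f(L_\phi\cap\Bb^m)\subset L_\psi$.
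\end{lemma}

\begin{proof}
Since $f$ maps sphere to sphere, $1-\norm{\psi^nf(0)}\leq C(1-\norm{\phi^n0})^{1/4}$. The right side decays exponentially, so $\psi$ is loxodromic. Continuity gives $f(x_\phi^\pm)=x_\psi^\pm$. Choose Siegel coordinates in which
\begin{equation}\label{eq:normal}
\phi(w,z)=(\lambda^2w,\lambda Uz),\qquad\psi(w,z)=(\mu^2w,\mu Vz),\qquad f=(u,v).
\end{equation}
Since $f$ does not increase distances, $0<\lambda\leq\mu<1$. We must show that $v(w,0)=0$.

\emph{Case 1: $\lambda<\mu$.} Pick $\alpha<1/2$ with $\lambda^{2\alpha}<\mu$. Then
$$
\mu^n\norm{v(w,0)}=\norm{v(\lambda^{2n}w,0)}=O(\lambda^{2\alpha n}),
$$
so $v(w,0)=0$.

\emph{Case 2: $\lambda=\mu$.} The function $u(\cdot,0)$ is a self-map of the right half-plane. By the Julia--Wolff--Carath\'eodory theorem, $u(w,0)/w$ has a non-tangential limit $a\in[0,\infty)$ at infinity. This quotient is invariant under $w\mapsto\lambda^{-2}w$, so $u(w,0)=aw$. Then $\norm{v(w,0)}^2<a\re w$. So $v(\cdot,0)$ tends to zero on the imaginary axis, and vanishes by Schwarz reflection.
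\end{proof}

\begin{lemma}\label{lem:axes}
Suppose $\Gamma<\Aut(\Bb^m)$ has at least two limit points. Then there is a loxodromic $\phi\in\Gamma$ such that every complex line joining $x_\phi^-$ to another point of $\Lambda(\Gamma)$ is a limit of lines $L_\gamma$ with $\gamma\in\Gamma$ loxodromic.
\end{lemma}

\begin{proof}
If $\Gamma$ fixes no point of $\partial\Bb^m$, then each pair of distinct limit points is a limit of pairs $(x_\gamma^+,x_\gamma^-)$, and any loxodromic $\phi$ will do. This standard fact is proved in \cite[Proposition 5.2]{HPSSWZ}. It is stated there for Zariski dense groups, but the proof uses only the absence of a fixed boundary point.

Otherwise we may assume that $\Gamma$ fixes $\infty$. Let $(w_0,z_0)$ be a limit point other than $\infty$, and choose $\gamma_n\in\Gamma$ with $\gamma_n(1,0)\to(w_0,z_0)$. Each $\gamma_n$ multiplies $\re w-\norm z^2$ by a constant $\lambda_n^2$, and acts on $z$ by $z\mapsto\lambda_nU_nz+b_n$ with $U_n$ unitary. Here $\lambda_n\to0$ and $b_n\to z_0$. So for large $n$ the element $\gamma_n$ is loxodromic with $x_{\gamma_n}^-=\infty$. Its line is the vertical line over $(I-\lambda_nU_n)^{-1}b_n$, and this point tends to $z_0$.
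\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Choose $\phi\in\Gamma_f$ by Lemma~\ref{lem:axes}, and take coordinates as in \eqref{eq:normal}. Let
$$
W:=\{z\in\Cb^{m-1}:\partial_wv(\cdot,z)\equiv0\}.
$$
Equivariance gives $\lambda UW=W$. Among complex lines meeting the ball, being mapped into a line is a closed condition. So by the two lemmas, the vertical line through any finite limit point $(w_0,z_0)$ is mapped into a line. That line is vertical because $f(\infty)=\infty$. Hence $z_0\in W$. Since $\Lambda(\Gamma_f)$ lies in no hyperplane, $W$ spans $\Cb^{m-1}$.

We claim that $W$ is a complex cone. On the ball $\norm z^2<\re w$, expand $\partial_wv(w,z)=\sum_{k\geq0}P_k(w,z)$, where $P_k$ is a homogeneous polynomial of degree $k$ in $z$. Choose $n_j\to\infty$ with $U^{n_j}\to I$. Suppose that $P_i(w,\cdot)$ vanishes on $W$ for all $i<k$. Then for $z\in W$,
$$
P_k(w,z)=\lim_{j\to\infty}\lambda^{-kn_j}\,\partial_wv(w,\lambda^{n_j}U^{n_j}z)=0.
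$$
By induction every $P_k(w,\cdot)$ vanishes on $W$, and the claim follows. (A similar rescaling appears in \cite[Section 7]{HPSSWZ}.)

For a unit vector $z_0\in W$, Proposition~\ref{prop:vertical} now applies to the proper map $\Pc^2\ni(w,\tau)\mapsto f(w,\tau z_0)$. So the derivative of $f$ at $(1,0)$ preserves the lengths of the vectors $(1,0)$ and $(0,z_0)$. Such vectors span $\Cb^m$, and Lemma~\ref{lem:isom} completes the proof.
\end{proof}

\section{Prescribing the norm on the boundary}\label{sec:norm}

In this section we prove Theorem~\ref{thm:norm}. Put $Y:=\partial X$ and
$$
\sigma:=2s+1,\qquad r:=\sigma+(2m+1)(2\sigma+1),\qquad L:=2(8r+m+5).
$$
Positive constants denoted $C,c,C_1,\dots$ depend only on $m$ and $s$, while $C_X,c_X$ may also depend on $X$ and $\Psi$. Statements involving a scale $\eps$ hold for all sufficiently small $\eps$. The threshold may depend on $X$, $\Psi$ and the other parameters, but not on points of $Y$. Likewise, limits as $\eps\to0$ are uniform in points of $Y$.

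\subsection{Adapted coordinates}
The model for $Y$ is the Heisenberg group $\Hsf:=\partial\Pc^m$, with coordinates $\xi=(\im w,z)\in\Rb\times\Cb^{m-1}$. Its left translations are the motions with $V=I$. Lebesgue measure is invariant under translations and inversion, and $d_\Hsf(\pi,\xi):=\abs{w(\pi^{-1}\xi)}^{1/2}$ is a metric.

By the embedding theorem of Forn\ae ss~\cite{Fornaess}, a neighborhood $X'$ of $\overline X$ embeds in some $\Cb^n$ so that $X=X'\cap D$. Here $D$ is a bounded strongly convex domain whose boundary is smooth and transverse to $X'$. Let $\varrho$ be a defining function of $D$ with positive definite Hessian along $\partial D$. For $p\in Y$ write
$$
\varrho(\zeta)=-\re l_p(\zeta)+\re Q_p(\zeta)+\mathcal L_p(\zeta)+O(\norm{\zeta-p}^3),
$$
where $l_p$, $Q_p$ and $\mathcal L_p$ are complex linear, complex quadratic and Hermitian forms in $\zeta-p$. On $\overline D$ we have $\re l_p\geq c_X\norm{\zeta-p}^2$. The same bound holds for $\re(l_p-Q_p)$ within a fixed distance of $p$. Set
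$$
w_p:=l_p-(1+A_0l_p)^{-\tau_0}Q_p.
$$
On $\overline D$ the factor $(1+A_0l_p)^{-\tau_0}$ lies within $2\tau_0$ of the interval $[0,1]$, and away from $p$ it tends to $0$ as $A_0\to\infty$. So we can fix $\tau_0>0$ small and then $A_0$ large such that
\begin{equation}\label{eq:peak}
\re w_p(\zeta)\geq c_X\norm{\zeta-p}^2\quad\text{for }\zeta\in\overline X.
\end{equation}

Choose uniformly bounded $\Cb^{m-1}$-valued linear functions $z_p$ of $\zeta-p$ with $\norm{z_p}^2=\mathcal L_p$ on the complex tangent space of $Y$ at $p$. Then $(w_p,z_p)$ is holomorphic on a fixed neighborhood of $\overline X$, and is a chart of uniform size for $X'$ at $p$. Let $Z_{p,\eps}:=(w_p/\eps^2,z_p/\eps)$. Since $w_p=l_p-Q_p+O(\norm{\zeta-p}^3)$,
\begin{equation}\label{eq:model}
\eps^{-2}\varrho\circ Z_{p,\eps}^{-1}\to\norm z^2-\re w\quad\text{in }\Cc^\infty_{\rm loc}(\Cb^m).
\end{equation}
The map $\xi_{p,\eps}:=(\im w_p/\eps^2,z_p/\eps)$ restricts to a chart for $Y$ near $p$. Call its inverse $\kappa_{p,\eps}$. By \eqref{eq:model}, $Z_{p,\eps}\circ\kappa_{p,\eps}$ converges smoothly to the parametrization of $\Hsf$ by $\xi$.

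Let $U$ be the closed Euclidean unit ball in $\Rb\times\Cb^{m-1}$. For a scalar or vector valued function $F$ on $Y$, and $p,x\in Y$, define
$$
\abs F_{x,\eps}:=\norm{F\circ\kappa_{x,\eps}}_{\Cc^r(U)},\qquad d(p,x):=\abs{w_p(x)}^{1/2},\qquad\ell=\ell(p,x):=1+\frac{d(p,x)^2}{\eps^2}.
$$
The seminorm $\abs\cdot_{x,\eps}$ is non-decreasing in $\eps$ and submultiplicative up to a factor $C$.

\begin{lemma}\label{lem:charts}\
\begin{enumerate}
\item Fix $A\geq1$. If $\ell(p,x)\leq A$, then $Z_{p,\eps}\circ Z_{x,\eps}^{-1}$ differs from a motion by $o(1)$ on compact sets.
\item For all $p,x\in Y$ we have $\abs{Z_{p,\eps}}_{x,\eps}\leq C_1\ell^2$ and $\Psi(p)\leq2\ell\,\Psi(x)$. Also $\abs{1+w_p/\eps^2}\geq c\,\ell^{1/2}$ on $\kappa_{x,\eps}(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=Z_{p,\eps}\circ Z_{x,\eps}^{-1}$. By \eqref{eq:peak}, $\norm{x-p}\leq C_X\eps\ell^{1/2}$. This gives the bound on $\Psi(p)$, and also $\norm{F(0)}\leq C_X\ell$. Since $dw_p(x)-dw_x(x)=O(\norm{x-p})$, Taylor's formula gives
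\begin{equation}\label{eq:osc}
\norm{F-F(0)}\leq C_X\ell^{1/2}
\end{equation}
on any fixed compact set, with a constant depending on that set.

So for bounded $\ell$ the maps $F$ form a normal family. By \eqref{eq:model}, each limit $(T_1,T')$ as $\eps\to0$ satisfies $\re T_1-\norm{T'}^2=\re w-\norm z^2$. Applying $\partial\bar\partial$ shows that $\partial_wT'=0$ and that $\partial_zT'$ is everywhere unitary, hence constant. It follows that $(T_1,T')$ is a motion. This proves (1).

By \eqref{eq:osc}, Cauchy's estimates and $\re w_p\geq0$, the two remaining bounds in (2) hold with right sides $C_X\ell$ and $c_X\ell$. These imply the stated bounds once $\ell$ exceeds some $A$ depending on $X$. For $\ell\leq A$ we use (1), since a motion satisfies $\norm{F(0)}\leq C\ell$ and \eqref{eq:osc} with constants independent of $X$.
\end{proof}

Because $w_p(x)+w_x(p)=O(\norm{x-p}^2)$, the quantity $\ell(p,x)$ stays bounded exactly when $p=\kappa_{x,\eps}(\pi)$ with $\pi$ bounded. For such $p$, part (1) says that
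\begin{equation}\label{eq:transition}
Z_{p,\eps}\circ\kappa_{x,\eps}(\xi)=V(\pi^{-1}\xi)+o(1)\quad\text{in }\Cc^r_{\rm loc},
\end{equation}
where $V$ is a unitary rotation of the $z$ variable depending on $p,x,\eps$. In particular $d/\eps\to d_\Hsf$ in the chart $\kappa_{x,\eps}$. By \eqref{eq:model}, a suitable multiple $\nu$ of the measure $\abs{d^c\varrho\wedge(dd^c\varrho)^{m-1}}$ on $Y$ has the property that the density of $\eps^{-2m}\kappa_{x,\eps}^*\nu$ tends to $1$ locally uniformly. Hence, for sufficiently close points and small $t$,
\begin{equation}\label{eq:quasi}
\begin{gathered}
d(p,x)\leq2d(x,p),\qquad d(p,y)\leq2d(p,x)+2d(x,y),\\
ct^{2m}\leq\nu\{y:d(x,y)\leq t\}\leq Ct^{2m}.
\end{gathered}
\end{equation}

Let $T_pF$ be the Taylor polynomial of $F$ at $p$ of degree $r-1$ in the coordinates $\xi_{p,\eps}$. It is a function on all of $Y$, and does not depend on $\eps$.

\begin{lemma}\label{lem:taylor}
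If $\eps\leq\eps'$ are small, then
$$
\abs{F-T_pF}_{x,\eps}\leq C(\eps/\eps')^r\ell^{4r}\left(\abs F_{p,\eps'}+\abs F_{x,\eps'}\right),
$$
where $\ell$ is computed at scale $\eps$.
\end{lemma}

\begin{proof}
Let $\tau=\eps/\eps'$ and $\chi=\xi_{p,\eps}\circ\kappa_{x,\eps}$, so that $\norm\chi_{\Cc^r(U)}\leq C_1\ell^2$.

Suppose $C_1\ell^2\tau\leq1$. Then $\abs{w_p}\leq\eps\eps'$ on $\kappa_{x,\eps}(U)$. By \eqref{eq:peak} this set lies in the chart at $p$, so $\kappa_{x,\eps}=\kappa_{p,\eps}\circ\chi$. On $\tau^{-1}U$, the derivatives of order $r$ of $F\circ\kappa_{p,\eps}$ are at most $\tau^r\abs F_{p,\eps'}$. Thus on $\chi(U)$, all derivatives of $(F-T_pF)\circ\kappa_{p,\eps}$ up to order $r$ are at most $C\tau^r\ell^{2r}\abs F_{p,\eps'}$. Composing with $\chi$ costs a further factor $C\ell^{2r}$.

Otherwise $1\leq C\tau^r\ell^{2r}$, and it is enough to note that $\abs F_{x,\eps}\leq\abs F_{x,\eps'}$ and $\abs{T_pF}_{x,\eps}\leq C\ell^{2r}\abs F_{p,\eps'}$.
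\end{proof}

\subsection{Sums of peak functions}
Fix $0<\eta\leq1/10$. Let $\Nc\subset Y$ be a maximal set with $d(p,p')\geq\eta\eps$ for all distinct $p,p'\in\Nc$. By \eqref{eq:quasi}, there is a Borel partition $\{Y_p\}_{p\in\Nc}$ of $Y$ with
$$
\{y:d(p,y)\leq\eta\eps/8\}\subset Y_p\subset\{y:d(p,y)\leq2\eta\eps\}.
$$
Let $\mu_p:=\eps^{-2m}\nu(Y_p)$, so that $\mu_p\geq c\eta^{2m}$. For all $A\geq1$ and $x\in Y$,
\begin{equation}\label{eq:count}
\sum_{p\in\Nc:\ \ell(p,x)\leq A}\mu_p\leq CA^{m+1}.
\end{equation}
Indeed, this follows from \eqref{eq:quasi} if $A\eps^2\leq c_X$. If not, the total mass is at most $C_XA^m$, and $A\geq C_X$ because $\eps$ is small. Summing over dyadic ranges of $\ell$ gives
\begin{equation}\label{eq:sums}
\sum_{p\in\Nc}\mu_p\,\ell^{-m-2}\leq C,\qquad\sum_{p\in\Nc}\sqrt{\mu_p}\,\ell^{-m-2}\leq C\eta^{-m}.
\end{equation}

For $Z=(w,z)\in\Cb^m$, define
$$
\Phi(Z):=(1+w)^{-L}\left(1,Z,Z^{\otimes2},\dots,Z^{\otimes r}\right)\in\Vc:=\bigoplus_{j=0}^r{\rm Sym}^j\Cb^m.
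$$
Let $H_0$ and $H_1$ be the constant multiples of $\abs{1+w}^{-2L}$ and $\norm\Phi^2$ with integral $1$ over $\Hsf$. Both are invariant under unitary rotations of $z$. Write $\Phi_p$ and $H_{i,p}$ for the compositions of $\Phi$ and $H_i$ with $Z_{p,\eps}$. By \eqref{eq:peak}, $\Phi_p$ is holomorphic near $\overline X$. By Lemma~\ref{lem:charts},
\begin{equation}\label{eq:decay}
\abs{\Phi_p}_{x,\eps}+\abs{H_{0,p}}_{x,\eps}+\abs{H_{1,p}}_{x,\eps}\leq C\ell^{4r-L/2}=C\ell^{-4r-m-5}.
\end{equation}

\begin{lemma}\label{lem:riemann}
If $F\in\{1,\Psi\}$ and $i\in\{0,1\}$, then
$$
\Big|F-\sum_{p\in\Nc}\mu_pF(p)H_{i,p}\Big|_{x,\eps}\leq C\eta F(x).
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:charts}, \eqref{eq:sums} and \eqref{eq:decay}, the terms with $\ell>1/\eta$ contribute at most $C\eta F(x)$. The number of other terms is bounded independently of $\eps$, and we view them in the chart $\kappa_{x,\eps}$. Their cells cover a $d_\Hsf$-ball of radius $c\eta^{-1/2}$ about $0$. The cell of $p=\kappa_{x,\eps}(\pi)$ lies within distance $3\eta$ of $\pi$ and has Lebesgue measure $(1+o(1))\mu_p$. Also $F(p)=(1+o(1))F(x)$. By \eqref{eq:transition}, these terms therefore form, up to $o(1)$ in $\Cc^r(U)$, a Riemann sum for
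$$
F(x)\int_\Hsf H_i(\pi^{-1}\xi)\,d\pi=F(x).
$$
For $\xi\in U$, the $\xi$-derivatives of the integrand up to order $r$ are at most $C(1+\abs{w(\pi)})^{-m-1}$. Their oscillation as $\pi$ ranges over a cell is at most $C\eta(1+\abs{w(\pi)})^{-m-1}$. So the errors from discretizing and from truncating the integral are both at most $C\eta F(x)$. Finally, $\abs{F-F(x)}_{x,\eps}=o(1)$.
\end{proof}

\begin{lemma}\label{lem:square}
There is $0<c_0\leq1$ with the following property. Let $P(\xi)$ be a real polynomial of degree less than $r$ whose derivatives at $0$, including $P(0)$, are at most $c_0$ in absolute value. Let $\frac12\leq b\leq1$. Then $bH_1+PH_0=\norm{B\Phi}^2$ on $\{w\neq-1\}$ for some linear map $B:\Vc\to\Vc$ with $\norm B\leq C$.
\end{lemma}

\begin{proof}
The function $P(\im w,z)$ is a Hermitian form in the monomials in $Z$ of degree at most $r$. So $PH_0$ is a Hermitian form in $\Phi$ of norm at most $Cc_0$. For small $c_0$ its sum with $bH_1$ is positive definite, and we take $B$ to be the square root.
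\end{proof}

\subsection{Proof of Theorem~\ref{thm:norm}}
Let $0<\theta\leq1/2$ be a constant, to be chosen in terms of $m$ and $s$. Put
$$
a:=\theta^\sigma,\qquad\eta:=\theta^{2\sigma+1},\qquad R:=\eta^{-m-1},\qquad\eps_k:=\theta^k\eps_0.
$$
Note that $\theta^{r-\sigma}=\eta^{2m+1}$. Call distinct points $p,p'\in\Nc$ \emph{neighbors} if $d(p,p')$ or $d(p',p)$ is at most $R\eps$. By \eqref{eq:quasi} and \eqref{eq:count}, each point has at most $n_0$ neighbors, where $n_0$ depends only on $m,s,\theta$. Let $n_1$ be the number of monomials in $\xi$ of degree less than $r$, and set
$$
N:=n_1+(n_0+1)\dim\Vc.
$$
We choose $\eps_0$ last, so small that all the preceding estimates hold for $\eps\leq\eps_0$.

We construct maps $g_1,g_2,\dots$ into $\Cb^N$, each holomorphic near $\overline X$. With
$$
G_k:=g_1+\dots+g_k,\qquad E_k:=(1-a^{2k})\Psi-\norm{G_k}^2,
$$
they will satisfy, for all $x\in Y$,
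\begin{equation}\label{eq:induct}
\abs{g_k}_{x,\eps_k}\leq C_2\eta^{-m}a^{k-1}\Psi(x)^{1/2},\qquad\abs{E_k}_{x,\eps_k}\leq c_0a^{2k}\Psi(x).
\end{equation}
We start from $G_0=0$ and $E_0=0$. Suppose $g_1,\dots,g_k$ are given, and work at scale $\eps=\eps_{k+1}$.

\medskip\noindent\emph{Step 1: the next term.} For $p\in\Nc$, Lemma~\ref{lem:square} provides $B_p$ with
$$
\norm{B_p\Phi_p}^2=(1-a^2)H_{1,p}+\frac{T_pE_k}{a^{2k}\Psi(p)}H_{0,p}.
$$
Choose linear isometries $V_p:\Vc\to\Cb^N$ one at a time. We require the range of $V_p$ to be orthogonal to the coefficients of $T_pG_k$, and to the ranges already chosen at neighbors of $p$. The definition of $N$ leaves room for this. Set
$$
h_p:=a^k\sqrt{\mu_p\Psi(p)}\;V_pB_p\Phi_p,\qquad g_{k+1}:=\sum_{p\in\Nc}h_p.
$$
By Lemma~\ref{lem:charts} and \eqref{eq:decay},
\begin{equation}\label{eq:hp}
\abs{h_p}_{x,\eps}\leq Ca^k\sqrt{\mu_p\Psi(x)}\;\ell^{-4r-m-4}.
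\end{equation}
With \eqref{eq:sums}, this gives the first bound in \eqref{eq:induct} and determines $C_2$.

\medskip\noindent\emph{Step 2: the new error.} Since $\ip{h_p,T_pG_k}=0$, expanding $\norm{G_k+g_{k+1}}^2$ gives $E_{k+1}=S_1+S_2+S_3-S_4-S_5$, where
\begin{align*}
S_1&=(1-a^2)a^{2k}\Big(\Psi-\sum_p\mu_p\Psi(p)H_{1,p}\Big),&S_2&=E_k\Big(1-\sum_p\mu_pH_{0,p}\Big),\\
S_3&=\sum_p\mu_p(E_k-T_pE_k)H_{0,p},&S_4&=\sum_{p\neq p'}\ip{h_p,h_{p'}},\\
S_5&=2\re\sum_p\ip{h_p,G_k-T_pG_k}.
\end{align*}
We claim that $\abs{S_i}_{x,\eps}\leq C\eta a^{2k}\Psi(x)$ for each $i$.

For $S_1$ and $S_2$ this follows from Lemma~\ref{lem:riemann} and \eqref{eq:induct}.

For $S_3$, Lemma~\ref{lem:taylor} gives $\abs{E_k-T_pE_k}_{x,\eps}\leq C\theta^r\ell^{4r+1}a^{2k}\Psi(x)$. Now use \eqref{eq:decay}, \eqref{eq:sums} and $\theta^r\leq\eta$.

In $S_4$, pairs of neighbors contribute nothing. For any other pair, \eqref{eq:quasi} shows that $\ell(p,x)$ or $\ell(p',x)$ is at least $R^2/36$. So \eqref{eq:hp} and \eqref{eq:sums} give
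$$
\abs{S_4}_{x,\eps}\leq C\eta^{-2m}R^{-2}a^{2k}\Psi(x)=C\eta^2a^{2k}\Psi(x).
$$

For $S_5$, apply Lemma~\ref{lem:taylor} to each $g_j$ with $\eps'=\eps_j$:
\begin{align*}
\abs{G_k-T_pG_k}_{x,\eps}&\leq C\eta^{-m}\ell^{4r+1}\Psi(x)^{1/2}\sum_{j=1}^k\theta^{r(k+1-j)}a^{j-1}\\
&\leq C\eta^{-m}\ell^{4r+1}\Psi(x)^{1/2}\,\theta^{r-\sigma}a^k.
\end{align*}
Then \eqref{eq:hp} and \eqref{eq:sums} give $\abs{S_5}_{x,\eps}\leq C\eta^{-2m}\theta^{r-\sigma}a^{2k}\Psi(x)=C\eta a^{2k}\Psi(x)$.

This proves the claim. Since $\eta=\theta a^2$, we obtain $\abs{E_{k+1}}_{x,\eps}\leq C\theta a^{2k+2}\Psi(x)$, with $C$ independent of $\theta$ and $k$. Fix $\theta$ with $C\theta\leq c_0$. This closes the induction, and $N$ depends only on $m$ and $s$.

\medskip\noindent\emph{Step 3: convergence.} If $y\in X'$ is within distance $c_X\eps^2$ of $x\in Y$, then $\norm{Z_{p,\eps}(y)-Z_{p,\eps}(x)}\leq1/2$ for every $p$, and so $\norm{\Phi_p(y)}\leq C\norm{\Phi_p(x)}$. By \eqref{eq:decay}, \eqref{eq:sums} and the maximum principle, $g_k$ is therefore holomorphic and $O(a^k)$ on the $c_X\eps_k^2$-neighborhood of $\overline X$. Cauchy's estimates give
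$$
\norm{g_k}_{\Cc^s(\overline X)}=O(a^k\eps_k^{-2s})=O(\theta^k).
$$
So $g:=\sum g_k$ converges in $\Cc^s(\overline X)$. Since $E_k\to0$, we have $\norm g^2=\Psi$ on $Y$. \qed

\section{Constructing the examples}\label{sec:examples}

Let $N=N(m,1)$. We prove Theorem~\ref{thm:sharp} with $M_0=m+N$. Appending zero components preserves all the required properties, so it suffices to find examples with $M\leq M_0$. From now on constants may depend on all the data.

\subsection{Schottky groups}
Call $\gamma_1,\gamma_2\in\Usf(m,1)$ a \emph{Schottky pair} if the four sets
$$
D_b:=\{z\in\overline{\Bb^m}:\abs{J(b,z)}\leq1\},\qquad b\in\{\gamma_1^{\pm1},\gamma_2^{\pm1}\},
$$
are pairwise disjoint. This is an open condition. Each $b$ maps the complement of $D_b$ into $D_{b^{-1}}$, so the usual ping-pong argument applies. The group $\Gamma=\ip{\gamma_1,\gamma_2}$ is free, discrete and convex cocompact, and its limit set $\Lambda$ is nowhere dense in the sphere. The compact set
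$$
K:=\{z\in\overline{\Bb^m}:\abs{J(b,z)}\geq1\text{ for all four }b\}
$$
satisfies $\Gamma K=\overline{\Bb^m}\smallsetminus\Lambda$. Write $\Omega:=\partial\Bb^m\smallsetminus\Lambda$.

Almost every pair generates a Zariski dense subgroup of $\Aut(\Bb^m)$; see \cite[Lemma 6.8]{Bre} and \cite[Section 1]{HPSSWZ}. So any Schottky pair can be perturbed to such a pair.

\begin{lemma}\label{lem:invariant}
Let $\Psi:\Omega\to(0,\infty)$ be smooth and $\Gamma$-invariant. Then there is a non-constant $\Gamma$-invariant $\Cc^1$ map $g:\overline{\Bb^m}\smallsetminus\Lambda\to\Cb^{N+1}$, holomorphic in $\Bb^m$, with $\norm g^2=\Psi$ on $\Omega$.
\end{lemma}

\begin{proof}
Remove from projective space the complex hyperplanes tangent to the sphere at points of $\Lambda$. By the $\mathsf{KAK}$-decomposition, $\Gamma$ acts properly discontinuously on the remaining open set, and it acts freely since it has no torsion. In the quotient manifold, $X=\Gamma\backslash\Bb^m$ is relatively compact with smooth strictly pseudoconvex boundary $\Gamma\backslash\Omega$.

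The manifold $X$ is K\"ahler and homotopy equivalent to a graph. So it has no compact analytic subset of positive dimension. By the maximum principle, neither does a slightly larger strictly pseudoconvex domain $X'$. Hence $X'$ is Stein, by Grauert's solution of the Levi problem~\cite{Gra}. Take a non-constant holomorphic function $F$ on $X'$ with $\abs F^2<\Psi$ on $\partial X$. Apply Theorem~\ref{thm:norm} to $\Psi-\abs F^2$, and adjoin $F$ as a last component.
\end{proof}

\begin{lemma}\label{lem:holder}
Let $0<\alpha\leq1/2$. Let $f:\overline{\Bb^m}\smallsetminus\Lambda\to\Cb^M$ be non-constant, $\Cc^1$, and holomorphic in $\Bb^m$, with $\norm f=1$ on $\Omega$. Suppose there is $c>0$ such that for each $\gamma\in\Gamma$ some $\psi_\gamma\in\Usf(M,1)$ satisfies $f\gamma=\psi_\gamma f$ and
$$
\abs{J(\psi_\gamma,f(y))}\geq c\abs{J(\psi_\gamma,0)}\geq c^2\abs{J(\gamma,0)}^{2\alpha}\quad\text{for all }y\in K.
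$$
Then $f$ is an $\alpha$-H\"older proper map $\Bb^m\to\Bb^M$.
\end{lemma}

\begin{proof}
Since $K\cap\Lambda=\emptyset$, Equation~\eqref{eq:J} gives
\begin{equation}\label{eq:JK}
\abs{J(\gamma,y)}\geq c'\abs{J(\gamma,0)}\quad\text{for all }y\in K,\ \gamma\in\Gamma.
\end{equation}
Write $z\in\Bb^m$ as $\gamma y$ with $y\in K$. Then $1-\norm z\leq C\abs{J(\gamma,0)}^{-2}$. Differentiating $f=\psi_\gamma f\gamma^{-1}$ and using \eqref{eq:deriv}, we find
$$
\norm{df(z)}\leq C\frac{\abs{J(\gamma,0)}^2}{\abs{J(\psi_\gamma,0)}}\leq C\abs{J(\gamma,0)}^{2-2\alpha}\leq C(1-\norm z)^{\alpha-1}.
$$
By the Hardy--Littlewood lemma \cite[Section 6.4]{Rudin}, $f$ extends to an $\alpha$-H\"older map on $\overline{\Bb^m}$. Since $\Omega$ is dense in the sphere, $\norm f=1$ on the whole sphere. The maximum principle finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}(1)}
The example is an equivariant version of the Whitney map. Take a Schottky pair in $\Usf(m-1,1)$ generating a Zariski dense subgroup $\Gamma$ of $\Aut(\Bb^{m-1})$. Let it act on $\Bb^m$ by
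$$
\gamma(z',z_m)=\left(\gamma z',\ z_m/J(\gamma,z')\right).
$$
The generators remain a Schottky pair, and $\Lambda$ spans the hyperplane $\{z_m=0\}$. Let $g$ be given by Lemma~\ref{lem:invariant} with $\Psi=1$, and set
$$
f(z):=(z',\,z_mg(z))\in\Cb^{m+N}.
$$
Then $\norm f=1$ on $\Omega$, and $f\gamma=\psi_\gamma f$ with $\psi_\gamma(z',z'')=(\gamma z',z''/J(\gamma,z'))$. We have $J(\psi_\gamma,f(y))=J(\gamma,y)$ and $f(0)=0$. So by \eqref{eq:JK}, Lemma~\ref{lem:holder} applies with $\alpha=1/2$.

If $f$ were trivial, then $f(0)=0$ would force $\norm{f(z)}=\norm z$. Then $\norm g\equiv1$ in the ball and $g$ would be constant. So $f$ is non-trivial. Finally $\Lambda(\Gamma_f)$ contains $\Lambda$, and lies in a hyperplane by Theorem~\ref{thm:main}(2). \qed

\subsection{An equivariant map to the disc}
For the second example we need a representation which shortens distances only slightly, together with an equivariant map that sends $\Omega$ into the open disc.

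\begin{proposition}\label{prop:disc}
Let $0<\alpha<1/2$. There are a Schottky pair generating a Zariski dense group $\Gamma<\Aut(\Bb^m)$, a homomorphism $\rho:\Gamma\to\Aut(\Db)$, and a smooth $\rho$-equivariant map $h:\overline{\Bb^m}\smallsetminus\Lambda\to\Db$, holomorphic in $\Bb^m$, such that
\begin{equation}\label{eq:lengths}
\dist(0,\rho(\gamma)0)\geq2\alpha\dist(0,\gamma0)-C\quad\text{for all }\gamma\in\Gamma.
\end{equation}
Moreover, $\rho(\Gamma)$ consists of deck transformations of a holomorphic covering map $q$ from $\Db$ to a plane domain.
\end{proposition}

\begin{proof}
Fix $\kappa>1$ with $\kappa^{-2}\geq2\alpha$.

\medskip\noindent\emph{Step 1: a Fuchsian group.} Choose a Schottky pair $\gamma_1,\gamma_2\in\mathsf{SU}(1,1)$ generating a group $\Gamma_0$ whose quotient of $\Db$ is a pair of pants. Let $\Lambda_0$ be its limit set. By Koebe's theorem the quotient is a bounded domain $S\subset\Cb$ whose boundary is three disjoint circles. By reflection, the covering $u_0:\Db\to S$ extends across $\partial\Db\smallsetminus\Lambda_0$ with $u_0'\neq0$.

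Move the circles slightly to get a domain $S'\supset\overline S$ for which the inclusion $S\to S'$ is homotopic to a $\kappa$-quasiconformal homeomorphism. Let $q:\Db\to S'$ be the universal covering. Lift $u_0$ to $h_0:\Db\to\Db$, and define $\rho$ by $h_0\gamma=\rho(\gamma)h_0$. The quasiconformal map lifts to a $\rho$-equivariant $\kappa$-quasiconformal homeomorphism of $\Db$. By Mori's theorem \cite[Chapter III]{Ahl}, such a homeomorphism is $\frac1\kappa$-H\"older on $\overline\Db$. Hence
\begin{equation}\label{eq:mori}
\dist(0,\rho(\gamma)0)\geq\kappa^{-1}\dist(0,\gamma0)-C\quad\text{for all }\gamma\in\Gamma_0.
\end{equation}

\medskip\noindent\emph{Step 2: perturbing the group.} Let $j_0:\Gamma_0\to\Usf(m,1)$ be the standard embedding, acting through the coordinate $z_1$. It takes $\gamma_1,\gamma_2$ to a Schottky pair. Consider homomorphisms $j$ close to $j_0$ on these generators.

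First we compare distances. By convex cocompactness, every segment $[0,\gamma0]$ stays within a fixed distance $D_0$ of $\Gamma_0\cdot0$. So for any $T>0$, each $\gamma$ is a product of at most $1+\dist(0,\gamma0)/T$ elements which move $0$ by at most $T+2D_0$. Choose $T$ with $T+2D_0<\kappa T$. There are finitely many such elements, so for $j$ near $j_0$,
\begin{equation}\label{eq:perturb}
\dist(0,j(\gamma)0)\leq\kappa\dist(0,\gamma0)+\kappa T\quad\text{for all }\gamma\in\Gamma_0.
\end{equation}

Next, let $K'$ be a compact neighborhood in $\overline{\Bb^m}\smallsetminus(\Lambda_0\times\{0\})$ of the set $K$ for $j_0$ and of the two segments $[0,j_0(\gamma_i)0]$. For $j$ near $j_0$ it contains the corresponding sets for $j$. By ping-pong and the cocycle identity, $\abs{J(j(\gamma),0)}\geq\beta^{\abs\gamma}$, where $\abs\gamma$ is word length and $\beta>1$ is uniform in $j$. The nested ping-pong sets keep $j(\gamma)^{-1}0$ uniformly away from $K'$ when $\abs\gamma$ is large. So \eqref{eq:J} gives $\abs{J(j(\gamma),z)}\geq c\beta^{\abs\gamma}$ on $K'$.

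Fix an integer $k$ with $\beta^{2k}>3$. For a polynomial $P$ in one variable, the Poincar\'e series
$$
\Theta_jP(z):=\sum_{\gamma\in\Gamma_0}P\big((j(\gamma)z)_1\big)\,J(j(\gamma),z)^{-2k}
$$
then converges uniformly in $z\in K'$ and in $j$. It is holomorphic near each point of $\overline{\Bb^m}$ outside the limit set of $j(\Gamma_0)$. As $j\to j_0$, it tends uniformly on $K'$ to $\Theta P(z_1)$, where $\Theta$ denotes the same series for $\Gamma_0$ acting on the disc.

\medskip\noindent\emph{Step 3: $u_0$ is a ratio of Poincar\'e series.} This is a classical argument; compare Earle--Marden~\cite{EM}. Let $\mathcal A$ be the algebra of bounded continuous functions on $\overline\Db\smallsetminus\Lambda_0$ which are holomorphic in $\Db$. Let $A(\overline S)$ be the algebra of continuous functions on $\overline S$ which are holomorphic in $S$. The functions $\Theta Q/(u_0')^k$ with $Q\in\mathcal A$ descend to $\overline S$ and form an ideal of $A(\overline S)$.

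This ideal has no common zero. At $\zeta\in\Db$, take for $Q$ the Blaschke product with zero set $\Gamma_0\zeta\smallsetminus\{\zeta\}$, which converges because $\Lambda_0\neq\partial\Db$. At $\zeta\in\partial\Db\smallsetminus\Lambda_0$, take $Q(z)=((1+\bar\zeta z)/2)^n$ with $n$ large. The maximal ideals of $A(\overline S)$ correspond to points of $\overline S$, so the ideal contains $1$. That is, $\Theta Q=(u_0')^k$ for some $Q\in\mathcal A$. With $P=u_0Q$ we get $u_0=\Theta P/\Theta Q$.

The dilates $P(tz)$ and $Q(tz)$ converge to $P$ and $Q$ boundedly and locally uniformly on $\overline\Db\smallsetminus\Lambda_0$ as $t\nearrow1$. So we can replace $P$ and $Q$ by polynomials while changing $\Theta P(z_1)$ and $\Theta Q(z_1)$ arbitrarily little on $K'$.

\medskip\noindent\emph{Step 4: perturbing the map.} Choose $j$ close to $j_0$ with $\Gamma:=j(\Gamma_0)$ Zariski dense. Then $\Theta_jQ$ has no zero on $K'$, and $u:=\Theta_jP/\Theta_jQ$ is a smooth $\Gamma$-invariant function on $\overline{\Bb^m}\smallsetminus\Lambda$, holomorphic in $\Bb^m$. On $K'$ it is as close as we like to $u_0(z_1)$. So $u$ takes values in $S'$.

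The set $\overline{\Bb^m}\smallsetminus\Lambda$ is convex, so $u=q\circ h$ for a lift $h$ with $h(0)$ near $h_0(0)$. The loops $u([0,j(\gamma_i)0])$ are uniformly close to the loops $u_0([0,\gamma_i0])$. They therefore determine the same deck transformations, and $h\circ j(\gamma_i)=\rho(\gamma_i)\circ h$. Identify $\Gamma$ with $\Gamma_0$ through $j$. Then \eqref{eq:lengths} follows from \eqref{eq:mori} and \eqref{eq:perturb}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}(2)}
Take $\Gamma,\rho,h,q$ from Proposition~\ref{prop:disc}, and let $\vartheta$ be a holomorphic branch of $(q')^{-1/2}$ on $\Db$. Differentiating $q\circ\rho(\gamma)=q$ shows that, for a suitable lift of $\rho(\gamma)$ to $\mathsf{SU}(1,1)$,
$$
\vartheta(\rho(\gamma)\zeta)=\vartheta(\zeta)/J(\rho(\gamma),\zeta).
$$
By \eqref{eq:J}, the positive smooth function $\Psi:=(1-\abs h^2)/\abs{\vartheta\circ h}^2$ on $\Omega$ is therefore $\Gamma$-invariant. Let $g$ be given by Lemma~\ref{lem:invariant}, and set
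$$
f:=\big(h,\ (\vartheta\circ h)\,g\big):\overline{\Bb^m}\smallsetminus\Lambda\to\Cb^{N+2}.
$$
Then $\norm f=1$ on $\Omega$, and $f\gamma=\psi_\gamma f$ with
$$
\psi_\gamma(\zeta,\zeta')=\left(\rho(\gamma)\zeta,\ \zeta'/J(\rho(\gamma),\zeta)\right).
$$
Since $h(K)$ is a compact subset of $\Db$, Equations~\eqref{eq:J} and \eqref{eq:lengths} give the inequalities required in Lemma~\ref{lem:holder}. So $f$ is an $\alpha$-H\"older proper map $\Bb^m\to\Bb^{N+2}$. The group $\Gamma_f$ contains $\Gamma$, and so is Zariski dense.

It remains to see that $f$ is non-trivial. Since $f(\gamma0)=\psi_\gamma f(0)$ and $\abs{J(\rho(\gamma),h(0))}\to\infty$ as $\gamma$ leaves finite sets, we have $f(\Lambda)\subset\Cb\times\{0\}$. A trivial map is the restriction of a projective linear embedding, so triviality would put $\Lambda$ inside a complex line. As $m\geq2$, this contradicts the Zariski density of $\Gamma$. \qed

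\end{document}
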